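# Semistable reduction of Shimura varieties at Iwahori level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Siegel modular variety with Iwahori level at $p$ has a semistable compactification over $\mathbb Z_p$, for every genus and every prime. More generally, the Iwahori local model of any unramified group has a small equivariant semistable resolution, provided $p>2$ or the group is simply laced. No ramified base change is needed. Under the same hypotheses we prove Pappas's conjecture on regular equivariant modifications for all parahorics contained in a hyperspecial subgroup.

## 1. Introduction

Let $\mathcal A_{g,0}$ be the moduli stack over $\mathbb Z_p$ of principally polarized abelian schemes $A$ of dimension $g$ with a complete isotropic flag $H_1\subset\dots\subset H_g\subset A[p]$. Stroh [St] constructed its toroidal compactifications. He showed that their singularities are those of the stacks $\mathcal A_{g',0}$ with $g'\le g$. We resolve these singularities, and their analogues for other groups.

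A *semistable pair* over a discrete valuation ring $R$ with uniformizer $\pi$ is a scheme or Deligne–Mumford stack with a boundary divisor, étale locally of the form
$$\operatorname{Spec}R[t_0,\dots,t_d]/(t_0\cdots t_a-\pi),\qquad\text{boundary } t_{a+1}\cdots t_b=0 .$$
When the boundary is empty we say *semistable*. Over a $p$-adic integer ring, this means regular and flat with special fibre a reduced normal crossings divisor. This condition is local for the smooth topology. A birational morphism is *small* if it contracts no divisor.

### Previous results

Semistable models of $\mathcal A_{g,0}$ were known for $g=1$ (Deligne–Rapoport), $g=2$ (de Jong) and $g=3$ (Genestier [Ge1], who raised the question for all $g$). For $\mathrm{GL}_n$ at Iwahori level, they were known in the Drinfeld case and in low rank [Gö2]; see [Go] for candidates in general. Faltings treated the Siegel parahoric [F1] and gave toroidal resolutions for small matrices [F2].

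The preprint [Ge2] announced log smooth resolutions for $\mathrm{GL}_n$ and $\mathrm{GSp}_{2g}$. It relies on Lafforgue's compactification of $\mathrm{PGL}_r^{N+1}/\mathrm{PGL}_r$, whose general smoothness theorem was later withdrawn [La].

He, Pappas and Rapoport [HPR] classified the rare cases where the local model is itself semistable. Pappas conjectured that every local model has an equivariant modification that is regular with simple normal crossings special fibre ([Pa, §2.12], as formulated in [YZZ2]). Recent work proves this at *maximal* parahoric level for symplectic and orthogonal groups [PaZa, YZZ1, YZZ2].

### New results

**Theorem A.** *Let $g\ge1$, let $p$ be any prime, and let $\overline{\mathcal A}_{g,0}$ be Stroh's compactification for a smooth cone decomposition. There is a small projective morphism $\widetilde{\mathcal A}\to\overline{\mathcal A}_{g,0}$, an isomorphism over $\mathbb Q_p$, such that $\widetilde{\mathcal A}$ with its boundary is a semistable pair over $\mathbb Z_p$.*

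Over $\mathcal A_{g,0}$ the resolution is explicit. One makes the maps $\operatorname{Lie}(A/H_i)\to\operatorname{Lie}(A/A[p])$ admit Smith normal forms, and then makes all their elementary divisors comparable under divisibility.

**Theorem B.** *Let $G$ be an unramified reductive group over a $p$-adic field $F$, and $\mu$ a minuscule cocharacter with reflex field $E$. Assume that $p>2$ or that $G$ is simply laced. Let $\mathcal G$ be a parahoric model with $\mathcal G(O_F)$ contained in a hyperspecial subgroup, and let $M$ be the local model over $O_E$.*

1. *There are $\mathcal G$-equivariant projective morphisms $M^{\rm reg}\to M^{\log}\to M$, isomorphisms on generic fibres, such that $M^{\log}$ is log smooth over $O_E$, and $M^{\rm reg}$ is regular with special fibre supported on a simple normal crossings divisor.*
2. *If $\mathcal G$ is an Iwahori model, one can take $M^{\rm reg}=M^{\rm ss}$ semistable over $O_E$, with $M^{\rm ss}\to M$ small. The dual complex of its geometric special fibre is the order complex of the Bruhat poset $W/W_\mu$.*

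The proof is uniform and includes $E_6$ and $E_7$. Part 1 settles Pappas's conjecture for $\mathrm{GL}_n$ at every parahoric level.

**Theorem C.** *Let $(\mathbf G,\mathbf X)$ be a Shimura datum of abelian type, with $\mathbf G$ unramified at $p>2$. Let $E$ be a completion of the reflex field above $p$. Let $\mathsf K=\mathsf K_p\mathsf K^p$, with $\mathsf K^p$ sufficiently small and $\mathsf K_p$ a parahoric contained in a hyperspecial subgroup.*

*The canonical integral model of $\mathrm{Sh}_{\mathsf K}$ over $O_E$ has a projective modification, with the same generic fibre, which is regular with special fibre supported on a normal crossings divisor. If $\mathsf K_p$ is Iwahori, the modification can be chosen small and semistable. If moreover the datum is of Hodge type, it is the interior of a projective semistable pair.*

**Corollary D.** *For these Hodge type data, and for Siegel data at every $p$, the representations $H^i(\mathrm{Sh}_{\mathsf K,\overline E},\mathbb Q_p)$ and $H^i_c(\mathrm{Sh}_{\mathsf K,\overline E},\mathbb Q_p)$ of $\operatorname{Gal}(\overline E/E)$ are semistable for every parahoric $\mathsf K_p$.*

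We do not resolve the local models of ramified groups, nor those of parahorics contained in no hyperspecial subgroup.

### Method

We build the resolution from the generic fibre $X=G/P$. An affine open subset of $X$ determines an equivariant projective model, covered by translates of one affine chart (§2). For Lusztig's torus, this chart is toric (§3). At Iwahori level its polytope is an order polytope, and Stanley's unimodular triangulation [Sta] gives semistability (§4). Section 5 gives a second, elementary construction for $\mathrm{GSp}_{2g}$, which includes $p=2$. Smallness then carries the resolution across the boundary (§6).

The torus and its coordinates come from Lusztig [Lu] and Berenstein–Zelevinsky [BZ]. The inequalities that appear are familiar from string polytopes [Li] and from tropicalized potentials [BK, GS]. Blowing up ideals of minors, as in §5, goes back in this setting to [F1].

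## 2. The model attached to an affine open set

Let $K$ be the maximal unramified extension of a $p$-adic field, with ring of integers $O$, uniformizer $\pi$ and residue field $k$. Let $C$ be an algebraic closure of $K$, with valuation ring $O_C$, maximal ideal $\mathfrak m$, and valuation $v$ normalized by $v(\pi)=1$. Note that $\mathfrak m^2=\mathfrak m$.

Every $k$-point of a flat $O$-scheme of finite type lifts to an $O_C$-point. Hence a normal flat $O$-domain $A$ of finite type satisfies
$$A=\{f\in A[1/\pi] : f(x)\in O_C\text{ for all }x\in(\operatorname{Spec}A)(O_C)\}.\tag{1}$$
Indeed, if $f\notin A$, then $f$ has a pole along a component of the special fibre. A lift $x$ of a general point of that component has $v(f(x))<0$.

Let $\mathcal G$ be a smooth affine $O$-group with connected fibres. Put
$$\mathcal G^+=\ker\big(\mathcal G(O_C)\to\mathcal G(k)\big).$$

**Lemma 2.1.** *Let $\mathcal G$ act on an $O$-scheme $Z$ of finite type, and let $x\in Z(O_C)$ have reduction $\bar x$. Let $f$ be a section of a line bundle on an open neighbourhood $V$ of $\bar x$. Suppose that $f$ does not vanish identically on $V\cap\mathcal G(k)\bar x$, and that $f(gx)\ne0$ in the generic fibre for all $g\in\mathcal G^+$. Then $f(\bar x)\neq0$.*

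*Proof.* The point $x$ is defined over the integers $O'$ of a finite extension of $K$. Pull $f$ back along the orbit map to an open neighbourhood of the identity in $\mathcal G_{O'}$. Its reduction is nonzero and $\mathcal G_k$ is integral, so its zero scheme is flat over $O'$. If this zero scheme contained $1\in\mathcal G(k)$, it would contain a point of $\mathcal G^+$. ∎

**Proposition 2.2.** *Let $X$ be a projective homogeneous $\mathcal G_K$-variety. Let $X^\circ$ be the nonvanishing locus of a nonzero section $\sigma$ of an ample linearized line bundle $L$. Put*
$$\Omega=\{x\in X(C):\mathcal G^+x\subset X^\circ(C)\}.$$
*Then $X$ has a normal flat projective model $Y$ with $\mathcal G$-action, containing an affine open $U$ such that*
$$U_K=X^\circ,\qquad U(O_C)=\Omega,\qquad Y=\bigcup_{g\in\mathcal G(O)}gU .$$

*Proof.* Let $H\subset H^0(X,L)$ be the $O$-span of $\mathcal G(O)\sigma$. It is finitely generated, because the coordinates of $g\mapsto g\sigma$ lie in $\mathcal O(\mathcal G)[1/\pi]$.

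The group $\mathcal G(O)$ is dense in $\mathcal G_K$ and surjects onto $\mathcal G(k)$. So $H_K$ is a representation of $\mathcal G_K$. Its matrix coefficients in a basis of $H$ are integral on $\mathcal G(O)$, hence lie in $\mathcal O(\mathcal G)$. Thus $\mathcal G$ acts on $\mathbb P=\operatorname{Proj}\operatorname{Sym}H$.

By homogeneity $H_K$ has no base point, and by ampleness $X\to\mathbb P_K$ is finite. Let $Y$ be the normalization of $\mathbb P$ in $X$. It is finite over $\mathbb P$, normal and flat, with generic fibre $X$. The group $\mathcal G$ acts on $Y$, since normalization commutes with smooth base change.

Let $U\subset Y$ be the nonvanishing locus of $\sigma$. It is affine. Its translates cover $Y$, because the translates of $\sigma$ span $H$. In particular $U$ meets every orbit, so Lemma 2.1 gives $\Omega\subset U(O_C)$. The converse inclusion holds because $\mathcal G^+$ does not change reductions. ∎

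## 3. Computing $\Omega$ for Lusztig's torus

In this section $G$ is a split simple adjoint group over $O$, and $p>2$ unless $G$ is simply laced. Fix a pinning, with Borel subgroups $B=TN$ and $B^-=TN^-$, roots $\Phi$, simple roots $\alpha_i$ ($i\in I$), highest root $\tilde\alpha$, and homomorphisms $\varphi_i:\mathrm{SL}_2\to G$. Write $x_\gamma$ for the root subgroups, and put $x_i=x_{\alpha_i}$ and $y_i=x_{-\alpha_i}$.

Let $\lambda\neq0$ be a dominant minuscule coweight; this excludes type $G_2$. Put
$$\Psi=\{\beta\in\Phi:\langle\beta,\lambda\rangle=1\},\qquad d=|\Psi| .$$
Let $P\supset B$ be the parabolic whose unipotent radical has roots $\Psi$, and let $N_P^-$ be the opposite unipotent radical. Let $X=G_K/P_K$, with base point $o$.

For $J\subset I$, let $\mathcal G_J$ be the parahoric model whose group of $O$-points is the preimage in $G(O)$ of the standard parabolic $P_J(k)$. So $\mathcal G_\emptyset$ is an Iwahori model.

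### 3.1. The torus

Order $\Psi$ as a subset of the root poset. Its covering relations have the form $\beta<\beta+\alpha_i$. Its least element is a simple root and its greatest is $\tilde\alpha$.

For an element $w'$ of the Weyl group $W$, put $\operatorname{Inv}(w')=\Phi^+\cap w'\Phi^-$. The element $w=w_{0,P}w_0$ has $\operatorname{Inv}(w)=\Psi$. Given a reduced word $w=s_{i_1}\cdots s_{i_d}$, put $w_m=s_{i_1}\cdots s_{i_m}$ and $\beta_m=w_{m-1}\alpha_{i_m}$. Then $\operatorname{Inv}(w_m)=\{\beta_1,\dots,\beta_m\}$.

**Lemma 3.1.**

(a) *The sequences $(\beta_m)$ obtained in this way are exactly the linear extensions of $\Psi$. Any two reduced words of $w$ differ by commutations.*

(b) *Let $\alpha\notin\Psi$ be a simple root. There is a linear extension in which every $\alpha$-string of $\Psi$ is an interval. If $\operatorname{Inv}(w_m)$ is a union of $\alpha$-strings, then $w_m^{-1}\alpha$ is simple.*

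*Proof.* (a) If $\beta$ and $\beta+\alpha_i$ lie in $\Psi$, then $\alpha_i\notin\Psi$, so $w_m^{-1}\alpha_i>0$. Thus $w_m^{-1}(\beta+\alpha_i)<0$ implies $w_m^{-1}\beta<0$, and $(\beta_m)$ is a linear extension.

Incomparable roots of $\Psi$ are orthogonal, since neither their sum nor their difference is a root. Exchanging two consecutive incomparable roots therefore exchanges two commuting letters. Such exchanges connect all linear extensions.

(b) Choose a linear form that takes positive, $\mathbb Q$-independent values on the simple roots other than $\alpha$, and a sufficiently small positive value on $\alpha$. Ordering $\Psi$ by this form gives the first assertion.

For the second, $\operatorname{Inv}(s_\alpha w_m)=\{\alpha\}\cup s_\alpha\operatorname{Inv}(w_m)=\{\alpha\}\cup\operatorname{Inv}(w_m)$. Hence $s_\alpha w_m=w_ms_j$ for some $j$, and $w_m\alpha_j=\alpha$. ∎

Put $\dot s_i=\varphi_i\begin{pmatrix}0&1\\-1&0\end{pmatrix}$, $\dot w_m=\dot s_{i_1}\cdots\dot s_{i_m}$, and
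$$b_i(z)=x_i(z^{-1})\,\alpha_i^\vee(z^{-1})=y_i(z)\,\dot s_i\,y_i(z^{-1}).$$
Write $z_m=z_{\beta_m}$. Since the word is reduced,
$$b_{i_1}(z_1)\cdots b_{i_m}(z_m)\in B\cap N^-\dot w_mN^- .\tag{2}$$
The point $o^-=\dot w^{-1}o$ is fixed by $B^-$. Define
$$\Theta:\mathbb G_m^\Psi\to X,\qquad \Theta(z)=b_{i_1}(z_1)\cdots b_{i_d}(z_d)\,o^-=x_{i_1}(c_1)\cdots x_{i_d}(c_d)\,o^- ,$$
where
$$c_m=z_m^{-1}\,\alpha_{i_m}(h_{m-1}),\qquad h_m=\prod_{l\le m}\alpha_{i_l}^\vee(z_l^{-1}).$$
By Lemma 3.1(a), $\Theta$ is independent of the word, and the pair $(i_m,c_m)$ depends only on $\beta_m$. The monomial change of coordinates $z\mapsto c$ is invertible.

The $c_m$ are the standard affine coordinates on the Bott–Samelson variety for $B^-$. The locus where they are all nonzero lies in its open cell $B^-wB^-/B^-$, which maps isomorphically onto $N_P^-o$. So $\Theta$ is an open immersion.

Let $X^\circ$ be its image. The complement of this affine open set is a divisor, which is ample because $X$ has Picard rank one. A multiple of it is linearizable, so Proposition 2.2 applies. Write $\Omega_J$ for the set $\Omega$ attached to $\mathcal G_J$.

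### 3.2. The polytope

Let $\ell_m$ be the linear form on $\mathbb R^\Psi$ such that $v(c_m)=\ell_m(v(z))$. Define
$$\Pi_J=\{q\in[0,1]^\Psi:\ q_\beta\le q_\gamma\text{ if }\beta\le\gamma,\quad \ell_m(q)\ge0\text{ if }i_m\in J\}.$$
This is a rational polytope containing $0$. For $J=\emptyset$ it is the order polytope of $\Psi$.

**Proposition 3.2.** $\Omega_J=\{\Theta(z):v(z)\in\Pi_J\}$.

We first find generators of $\mathcal G_J^+$.

**Lemma 3.3.** *The group $\mathcal G_J^+$ is generated by $T^+$, the groups $x_i(\mathfrak m)$ for $i\in I$, the group $x_{-\tilde\alpha}(\pi\mathfrak m)$, and the groups $y_j(\mathfrak m)$ for $j\in J$.*

*Proof.* By the big cell of $\mathcal G_J$, the group $\mathcal G_J^+$ is generated by $T^+$, the $x_\gamma(\mathfrak m)$ for roots $\gamma$ of $P_J$, and the $x_\gamma(\pi\mathfrak m)$ for the other roots.

Suppose a group contains $x_\gamma(\mathfrak a)$ and $x_\delta(\mathfrak b)$, where $\mathfrak a,\mathfrak b$ are ideals and $\gamma+\delta$ is a root. We claim that it contains $x_{\gamma+\delta}(\mathfrak{ab})$. In the simply laced case, $[x_\gamma(a),x_\delta(b)]=x_{\gamma+\delta}(\pm ab)$. Otherwise the commutator is $x_{\gamma+\delta}(\epsilon ab)$, with $\epsilon\in\{\pm1,\pm2\}$, times at most one further root element. That element commutes with the first, and its parameter has degree three in $(a,b)$. Multiplying the commutators for $(a,b)$ and $(-a,-b)$ gives $x_{\gamma+\delta}(2\epsilon ab)$. Since $p>2$ in this case, the claim follows.

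Every positive root is reached from a simple root by adding simple roots. Every negative root is reached from $-\tilde\alpha$ in the same way. Every negative root of $P_J$ is reached by adding roots $-\alpha_j$ with $j\in J$. As $\mathfrak m^2=\mathfrak m$, the lemma follows. ∎

*Proof of Proposition 3.2.* Attach inequalities to the generating one-parameter subgroups $\xi$ as follows.

| Case | $\xi(s)$ | Inequalities |
|---|---|---|
| 1 | $x_i(s)$, $\alpha_i\in\Psi$ | $v(z_{\alpha_i})\ge0$ |
| 2 | $x_{-\tilde\alpha}(\pi s)$ | $v(z_{\tilde\alpha})\le1$ |
| 3 | $y_j(s)$, $j\in J$ | $v(c_m)\ge0$ whenever $i_m=j$ |
| 4 | $x_i(s)$, $\alpha_i\notin\Psi$ | $v(z_\beta)\le v(z_{\beta+\alpha_i})$ whenever $\beta,\beta+\alpha_i\in\Psi$ |

Together they define $\Pi_J$. For $x=\Theta(z)$ we prove two statements.

- If $\xi(\mathfrak m)x\subset X^\circ$, then the inequalities attached to $\xi$ hold.
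- If they hold, then for every $s\in\mathfrak m$ we have $\xi(s)x=\Theta(z')$ with $v(z')=v(z)$.

The first statement gives one inclusion of the proposition. The second gives the other, by Lemma 3.3 and because $t\in T^+$ multiplies $c_m$ by the unit $\alpha_{i_m}(t)$.

In each case we compute the coordinates $z'$ or $c'$ of $\xi(s)x$ as rational functions of $s$. If $\xi(\mathfrak m)x\subset X^\circ$, these functions have no zero or pole in $\mathfrak m$. Recall that a polynomial with constant term $1$ has no zero in $\mathfrak m$ exactly when its coefficients are integral. In that case its values on $\mathfrak m$ are units.

**Case 1.** Here $\alpha_i=\beta_1$. Only $c_1$ changes, and $c_1'=c_1+s=c_1(1+sz_1)$. Both statements follow.

**Case 2.** Here $\tilde\alpha=\beta_d$. Put $i=i_d$. By (2), write $b=b_{i_1}(z_1)\cdots b_{i_{d-1}}(z_{d-1})$ as $n\dot w_{d-1}n'$ with $n,n'\in N^-$. Since $x_{-\tilde\alpha}$ is central in $N^-$,
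$$b^{-1}x_{-\tilde\alpha}(\pi s)\,b=n'^{-1}y_i(\pm\pi s)\,n'=y_i(\pm\pi s)\,\nu .$$
Here $\nu$ lies in the product of the negative root groups other than that of $-\alpha_i$. This subgroup is normalized by $\varphi_i(\mathrm{SL}_2)$, so $\nu$ fixes the point $b_i(z_d)o^-=y_i(z_d)\dot s_io^-$. Thus only $z_d$ changes, and $z_d'=z_d\pm\pi s$. Both statements follow.

**Case 3.** Put $f_m=1+s\sum_{l\le m,\ i_l=j}c_l$. We move $y_j(s)$ to the right through $\prod x_{i_m}(c_m)$. It commutes with $x_l$ for $l\ne j$. For $f'=f+sc$ we have
$$\begin{pmatrix}f^{-1}&0\\ s&f\end{pmatrix}\begin{pmatrix}1&c\\0&1\end{pmatrix}=\begin{pmatrix}1&c/(ff')\\0&1\end{pmatrix}\begin{pmatrix}f'^{-1}&0\\ s&f'\end{pmatrix}.$$
The factor left at the end lies in $B^-$ and fixes $o^-$. Therefore
$$c_m'=\frac{c_m}{f_{m-1}f_m}\quad(i_m=j),\qquad c_m'=c_m\,f_m^{-\langle\alpha_{i_m},\alpha_j^\vee\rangle}\quad(i_m\neq j).$$
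These functions have no zero or pole in $\mathfrak m$ exactly when all the $f_m$ have integral coefficients. That happens exactly when all $c_m$ with $i_m=j$ are integral. Both statements follow.

**Case 4.** Put $\alpha=\alpha_i$ and choose a word as in Lemma 3.1(b). We move $x_i(s)$ to the right, one $\alpha$-string at a time. We claim that when $m$ is the end of a string,
$$x_i(s)\prod_{l\le m}x_{i_l}(c_l)=\prod_{l\le m}x_{i_l}(c'_l)\cdot x_j\big(r\,\alpha_j(h_m)\big),\qquad r=\frac{s}{1+s\Sigma}.\tag{3}$$
Here $\alpha_j=w_m^{-1}\alpha$, and $\Sigma$ is the sum of the ratios $z_{\beta+\alpha}/z_\beta$ in the strings already passed.

For $m=0$ this is clear. For the inductive step, conjugate by $h_m$ to reduce to $h_m=1$. Let the next string begin with $\beta=w_m\alpha_l$. Put
$$c=1/z_\beta,\qquad a=z_{\beta+\alpha}/z_\beta,\qquad a'=z_{\beta+2\alpha}/z_{\beta+\alpha},$$
whenever these make sense. Since $\alpha+2\beta$ is not a root, $\langle\alpha_j,\alpha_l^\vee\rangle\in\{0,-1\}$. There are three possibilities.

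*The string has one element.* Then $x_j$ and $x_l$ commute, and nothing changes.

*The string has two elements.* Its letters are $l,j$, of type $A_2$, and its parameters are $c,\ 1/a$. With $e=1+ra$, we have
$$x_j(r)\,x_l(c)\,x_j\!\Big(\frac1a\Big)=x_l\!\Big(\frac ce\Big)\,x_j\!\Big(\frac ea\Big)\,x_l\!\Big(ca\cdot\frac re\Big),\qquad \alpha_l(h_{m+2})=ca .$$

*The string has three elements.* Its letters are $l,j,l$, of type $B_2$ with $\alpha_j$ short, and its parameters are $c,\ 1/a,\ ca/a'$. Put
$$e=1+r(a+a'),\qquad f=1+2ra+r^2a(a+a').$$
Then $\alpha_j(h_{m+3})=a'/a$, and
$$x_j(r)\,x_l(c)\,x_j\!\Big(\frac1a\Big)\,x_l\!\Big(\frac{ca}{a'}\Big)=x_l\!\Big(\frac cf\Big)\,x_j\!\Big(\frac f{ae}\Big)\,x_l\!\Big(\frac{cae^2}{a'f}\Big)\,x_j\!\Big(\frac{a'}a\cdot\frac re\Big).$$

To check these two identities, move all factors $x_j$ to the right. In suitable coordinates on the commutative group with roots $\alpha_l+\mathbb N\alpha_j$, the element $x_j(t)x_l(c)x_j(-t)$ is $c\cdot(1,t)$ in type $A_2$ and $c\cdot(1,t,t^2)$ in type $B_2$.

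In both cases $r$ is replaced by $r/e$, which proves (3). For $m=d$, the last factor of (3) fixes $o^-$, because $w\alpha_j=\alpha$ and $x_i$ fixes $o$. So the $c'_m$ are the coordinates of $x_i(s)x$.

Now argue by induction on the strings. If the ratios in the earlier strings are integral, then $s\mapsto r$ is a bijection of $\mathfrak m$. The new coordinates of the next string have no zero or pole in $\mathfrak m$ exactly when $e$ (and $f$, if present) has integral coefficients.

For a string with two elements, this says $a\in O_C$. For a string with three elements, it says that $a+a'$, $2a$ and $a(a+a')$ are integral. Here $p>2$, so this is equivalent to $a,a'\in O_C$. When these conditions hold, $c'_m/c_m$ is a unit for all $s\in\mathfrak m$. Both statements follow. ∎

## 4. Proof of Theorem B

We use the following facts from [PZ] and [HPR, §2].

- The local model $M$ is normal, flat and projective. It is compatible with unramified base change and with passage to the adjoint group.
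- It is the normalization of the Pappas–Zhu closure, which we recall in Step 2.
- Its geometric special fibre is the $\mu$-admissible locus. At Iwahori level this has $|W/W_\mu|$ irreducible components.

So we may assume that $G$ is adjoint and $E=F$. We first work over $K=F^{\rm nr}$, where $\mathcal G=\mathcal G_J$ for some $J$. Section 3 extends to $G_K$ by taking products over the simple factors, with $\Psi$ the disjoint union of their posets. A factor on which $\mu$ is trivial contributes a point. Let $U\subset Y$ be given by Proposition 2.2.

### Step 1. The model $Y$ is log smooth

Let $Q\subset\mathbb Z\oplus\mathbb Z^\Psi$ be the monoid of pairs $(n,m)$ such that $n+\langle m,q\rangle\ge0$ for all $q\in\Pi_J$. The toric algebra
$$A_J=O[\pi^nz^m:(n,m)\in Q]=O[Q]/([1,0]-\pi)$$
is normal and of finite type [KKMS, IV.3]. Its generic fibre is $X^\circ$. Its $O_C$-points are the $\Theta(z)$ with $v(z)\in\Pi_J$. Proposition 3.2 and (1) therefore give
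$$U=\operatorname{Spec}A_J .$$
The group $Q^{\rm gp}/\mathbb Z(1,0)$ is torsion free, and the toric boundary is the special fibre. So $U$ is log smooth over $O$ for the log structure defined by its special fibre. The translates of $U$ cover $Y$, so the same holds for $Y$.

### Step 2. The model $Y$ maps to $M$

Let $\mathcal X=G_O/P$. We view it as the orbit of $(u-\pi)^{-\lambda}$ in the affine Grassmannian with parameter $u-\pi$. It carries a $G$-torsor on $\mathbb A^1_u\times\mathcal X$, trivialized away from $u=\pi$. Let $\mathcal E_0$ be the restriction of this torsor to $u=0$.

Over $X$ the torsor $\mathcal E_0$ is trivialized, so $P_J$ defines a section of $\mathcal E_0/P_J$ there. Let $M'_J\subset\mathcal E_0/P_J$ be the closure of this section. This is the Pappas–Zhu closure. Indeed, their group over $O[u]$ is the dilatation of $G$ along $P_J$ at $u=0$, and its torsors are $G$-torsors with a $P_J$-reduction along $u=0$.

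Consider first $M'_\emptyset$. Let $V\subset M'_\emptyset$ be the preimage of the big cell $N_P^-o\subset\mathcal X$. Trivialize the torsor over this cell using the loop $n(u-\pi)^{-\lambda}$. Then $V$ is the closure in $N_P^-\times G/B$ of the graph of
$$n\longmapsto(-\pi)^\lambda n^{-1}B .$$
Let $V^\circ\subset V$ be the locus where the second coordinate lies in $\dot wN^-B/B$. It is affine. We need two properties of $V^\circ$.

*It contains $X^\circ$.* By (2), we can write $b=\prod b_{i_m}(z_m)\in B$ as $n\dot wn'$, with $n\in N_P^-$ and $n'\in N^-$. Then $\Theta(z)=no$ and $n^{-1}B=\dot wn'B$. The set $\dot wN^-B/B$ is stable under $T$, so $\Theta(z)\in V^\circ$.

*It meets every Iwahori orbit of the special fibre.* The closure of an orbit contains a fixed point, by Borel's theorem. A fixed point lies over $o$. The Iwahori subgroup of $G(k[[u]])$ acts on the fibre $G/B$ over $o$ through $g\mapsto(u^\lambda gu^{-\lambda})|_{u=0}$. The image contains $T$, the positive root groups of the Levi of $P$, and $N_P^-$. These generate $\dot wB\dot w^{-1}$. So the only possible fixed point is $(o,\dot wB)$, which lies in the open set $V^\circ$.

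The open set $V$ is the nonvanishing locus of a section of a line bundle on $M'_\emptyset$, and $V^\circ$ is such a locus in $V$. Applying Lemma 2.1 twice gives $\Omega_\emptyset\subset V^\circ(O_C)$.

Since $\Omega_J\subset\Omega_\emptyset$ and $V^\circ$ is affine, (1) yields a morphism $U\to V^\circ\to M'_J$ extending the inclusion of $X^\circ$. Its translates under $\mathcal G_J(O)$ agree on generic fibres, so they glue to a morphism $Y\to M'_J$. This morphism is equivariant by flatness. It lifts to $M_O$ because $Y$ is normal.

### Step 3. Subdivisions

The divisor of a monomial $\pi^nz^m\in A_J$ is supported on the special fibre of $U$. Its closure in $Y$ is $\mathcal G$-stable, because the connected group $\mathcal G_k$ preserves each component of $Y_k$. It is Cartier on $U$, hence on every translate of $U$, hence on $Y$.

Every monomial ideal of $A_J$ therefore extends to a $\mathcal G$-stable ideal on $Y$ that is trivial on $X$. Consequently every projective subdivision of the cone over $\{1\}\times\Pi_J$ defines an equivariant projective modification of $Y$. This modification is covered by translates of the corresponding toric modification of $U$.

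For general $J$, the Galois group acts on $\Psi$ through a finite group. Choose a smooth projective subdivision invariant under this group [AW], and subdivide it barycentrically. Then no cone contains two distinct conjugate rays. The resulting scheme $Y^{\rm reg}$ is regular, with special fibre supported on a simple normal crossings divisor.

For $J=\emptyset$, instead blow up all the ideals $(z_\beta,z_\gamma)$, and call the result $Y^{\rm ss}$. At each point above $U$, divisibility is a total preorder on the $z_\beta$ compatible with the order of $\Psi$. So the preimage of $U$ is covered by charts indexed by the linear extensions $\beta_1,\dots,\beta_d$. The ring of such a chart is generated by
$$t_0=z_{\beta_1},\qquad t_m=z_{\beta_{m+1}}/z_{\beta_m}\quad(0<m<d),\qquad t_d=\pi/z_{\beta_d}.$$
It is therefore
$$O[t_0,\dots,t_d]/(t_0\cdots t_d-\pi).\tag{4}$$
Thus $Y^{\rm ss}$ is semistable.

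Each irreducible stratum of $Y^{\rm ss}_k$ is $\mathcal G_k$-stable, so it meets the preimage of $U$. Hence the dual complex is that of the toric modification, namely Stanley's triangulation of $\Pi_\emptyset$. Its vertices are the indicator functions of the upper sets of $\Psi$, and its simplices are the chains of upper sets. The lattice of upper sets is the Bruhat poset $W/W_\mu$ [Pr]. Distinct conjugate upper sets have equal cardinality, so they never lie in a common simplex.

### Step 4. Descent

Choose the pinning of the hyperspecial model so that $\operatorname{Gal}(K/F)$ permutes the $\varphi_i$. This group fixes $J$, $\lambda$, $o$ and $o^-$. Since $\Theta$ is independent of the word, it is equivariant for the permutation action on $\Psi$.

Take $L$ to be the line bundle of a multiple of the divisor $X\setminus X^\circ$, and $\sigma$ its canonical section. Then the lattice $H$ is Galois stable, and the ideals of Step 3 can be chosen Galois stable. So $Y$, $Y^{\rm reg}$, $Y^{\rm ss}$ and their maps to $M_O$ descend to $O_F$. We obtain $M^{\log}$, $M^{\rm reg}$ and $M^{\rm ss}$. In the last two models, distinct conjugate components are disjoint, so the crossings remain simple.

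### Step 5. Smallness

Let $f:\widetilde M\to M$ be any of our modifications. Take an ample line bundle on $\widetilde M$. Its restriction to $X$ extends to the smooth model $\mathcal X$, which $M$ dominates. Twisting by the inverse of this extension gives an $f$-ample Cartier divisor $\widetilde D$ supported on the special fibre. Such a divisor is $\mathcal G$-stable.

For a Weil divisor $D$ on a normal scheme $Z$, put $R(Z,D)=\bigoplus_{n\ge0}\mathcal O_Z(nD)$. The next lemma needs no hypothesis on $p$, and completes the proof of Theorem B.

**Lemma 4.1.** *Let $\mathcal G$ be an Iwahori model. Let $f:\widetilde M\to M$ be equivariant, projective and an isomorphism on generic fibres, with $\widetilde M$ semistable. Then $f$ is small. Moreover, there is a Weil divisor $D$ supported on the special fibre of $M$ such that $R(M,D)$ is finitely generated and $\widetilde M=\operatorname{Proj}R(M,D)$.*

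*Proof.* By the Bruhat decomposition and smoothness, $\mathcal G(O)$ has $|W/W_\mu|$ orbits on $X(K)=\mathcal X(O)$. Each component of $\widetilde M_k$ has a smooth point lying on no other component, and this point lifts to $X(K)$. The components are $\mathcal G$-stable, so different components give different orbits. Hence $\widetilde M_k$ has at most $|W/W_\mu|$ components.

The strict transforms of the components of $M_k$ already account for this number. So $f$ is small.

Choose $\widetilde D$ as above and put $D=f_*\widetilde D$. By smallness, $f_*\mathcal O(n\widetilde D)=\mathcal O(nD)$. The rest follows from relative ampleness. ∎

## 5. The Siegel local model for every prime

Let $\Lambda=\mathbb Z_p^{2g}$ be a self-dual symplectic lattice, with an isotropic flag of direct summands $0=F_0\subset F_1\subset\dots\subset F_g$. Put $\Lambda_i=F_i+p\Lambda$. Let $\mathcal X$ be the Lagrangian Grassmannian of $\Lambda$, with universal quotient $\phi:\Lambda\otimes\mathcal O\to\mathcal Q$.

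The Iwahori local model $M$ of [dJ] is flat [Gö1]. So it is the closure of $\mathcal X_{\mathbb Q_p}$ in $\prod_{i=0}^g\operatorname{Gr}(g,\Lambda_i)$.

Write $I_j$ for the ideal of $j\times j$ minors. For $0\le j\le i\le g$, put
$$\mathfrak d_{ij}=I_j(\Lambda_i\otimes\mathcal O\to\mathcal Q)=\sum_{l\le j}p^{\,j-l}\,I_l(\phi|_{F_i}).$$
These ideals are stable under the Iwahori group scheme. Let $Y$ be the blow-up of $\mathcal X$ along all of them.

Locally on $Y$ there are bases in which
$$\phi|_{F_i}\equiv\operatorname{diag}(\delta_{i1},\dots,\delta_{ii})\pmod p,\qquad \delta_{i1}\mid\dots\mid\delta_{ii}\mid p,\qquad\mathfrak d_{ij}=(\delta_{i1}\cdots\delta_{ij}).\tag{5}$$
Indeed, in a local ring the invertible ideal $\mathfrak d_{i1}$ is generated by $p$ or by a matrix entry. In the first case take all $\delta_{ij}=p$. In the second, clear the row and column of that entry and use induction.

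By (5), the image of $\Lambda_i\otimes\mathcal O_Y$ in $\mathcal Q$ is locally free. This defines an equivariant projective morphism $Y\to M$. Let $M^{\rm ss}$ be the blow-up of $Y$ along all the ideals $(\delta_{ij},\delta_{i'j'})$. These ideals are globally defined and Iwahori-stable. None of the blow-ups changes the generic fibre.

**Proposition 5.1.** *For every $g$ and $p$, the scheme $M^{\rm ss}$ is semistable over $\mathbb Z_p$.*

*Proof.* Work over $O=\mathbb Z_p^{\rm nr}$, near closed points of the special fibre. Keep $F_g$ fixed and let the rest of the flag vary. Let $\mathrm{Fl}_i$ be the scheme of partial flags $F_i\subset\dots\subset F_g$. Let $Z_i$ be the blow-up of $\mathcal X\times\mathrm{Fl}_i$ along the $\mathfrak d_{i'j}$ with $i'\ge i$.

By $\mathrm{GL}(F_g)$-equivariance, $Z_1\to\mathrm{Fl}_1$ is a locally trivial fibration with fibre $Y$. So it suffices to prove that the blow-up of $Z_1$ along the ideals $(\delta_{ij},\delta_{i'j'})$ is semistable.

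**The scheme $Z_g$.** Locally on $\mathcal X$, the map $\phi|_{F_g}$ is a generic symmetric matrix. Over any field, a symmetric matrix of rank $r$ has an invertible principal $r\times r$ submatrix. After taking the Schur complement, we have a symmetric matrix $A$ and an element $\varpi=p$ with the following property: $\varpi$ and the entries of $A$ on and above the diagonal are part of a regular system of parameters.

Blow up the ideal $(A,\varpi)$. At a point above the given one, write $A=eA'$ and $\varpi=e\varpi'$, where $e$ defines the exceptional divisor. If $\varpi'$ is a unit, then all the $\mathfrak d_{gj}$ have become invertible.

Otherwise $A'$ has positive rank at the point, and we pass to its Schur complement $A''$. The equations $A''=0$ and $\varpi'=0$ cut out a subvariety of the exceptional projective bundle that is smooth over the centre, of the expected codimension. So the independent entries of $A''$, together with $\varpi'$, $e$ and the earlier exceptional parameters, are part of a regular system of parameters. Up to invertible factors, the $\mathfrak d_{gj}$ become the corresponding ideals for $(A'',\varpi')$. We repeat the process with this smaller matrix.

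It follows that $Z_g$ is regular, and that the nonunits among
$$t_0=\delta_{g1},\qquad t_j=\delta_{g,j+1}/\delta_{gj},\qquad t_g=p/\delta_{gg}$$
are part of a regular system of parameters. Locally replace $Z_g$ by $Z_g\times\mathbb G_m^g$, and multiply the $\delta_{gj}$ by the torus coordinates. This is harmless, since semistability is local for the smooth topology. Then $Z_g$ is smooth over
$$A_g=O[t_0,\dots,t_g]/(t_0\cdots t_g-p).$$

**From $Z_i$ to $Z_{i-1}$.** Write $\delta_l=\delta_{il}$. The ideals depend only on $\phi$ modulo $p$. So by (5) we may assume $\phi|_{F_i}=\operatorname{diag}(\delta_1,\dots,\delta_i)$.

Let $(\xi_1:\dots:\xi_i)$ be the equation of the hyperplane $F_{i-1}\subset F_i$. The ideal $I_l(\phi|_{F_{i-1}})$ is generated by the elements $\xi_n\prod_{s\in S}\delta_s$, with $|S|=l$ and $n\notin S$. Define
$$e_{ln}=\begin{cases}1&n\ge l,\\ \delta_l/\delta_n&n<l,\end{cases}\qquad\qquad\mathfrak b_l=(e_{ln}\xi_n)_{1\le n\le i}.$$
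Then $I_l=\delta_1\cdots\delta_l\,\mathfrak b_{l+1}$ and $pI_{l-1}\subset I_l$. Hence $\mathfrak d_{i-1,l}=I_l$. So $Z_{i-1}$ is locally the blow-up of $\mathbb P^{i-1}_{Z_i}$ along the $\mathfrak b_l$.

The matrices whose $(l,n)$ entry is divisible by $e_{ln}$ form an algebra. Changing the coordinates $\xi$ by an invertible matrix of this algebra preserves the formulas for the $\mathfrak b_l$. Given a point of $Z_{i-1}$, use the matrix $(\kappa_{ln}e_{ln})$, where the $\kappa_{ln}\in O$ have general reductions. After this change, $\xi_l$ generates $\mathfrak b_l$ at the given point, for every $l$.

On the resulting chart we may take $\xi_1=1$. Its ring is generated by $a_l=\xi_{l+1}/\xi_l$ and $a'_l=\delta_{l+1}/(\delta_la_l)$, and $\delta_{i-1,l}=\delta_la_l$. So $Z_{i-1}$ is locally the base change of $Z_i$ from $A_i$ to
$$A_{i-1}=A_i[a_l,a'_l:1\le l<i]\big/\big(a_la'_l-\delta_{i,l+1}/\delta_{il}\big).$$

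**Conclusion.** The scheme $Z_1$ is locally smooth over $A_1$. This is the $O$-subalgebra of $K[\delta_{ij}^{\pm1}]$ generated by $\delta_{g1}$, by $p/\delta_{gg}$, and by the ratios expressing the Gelfand–Tsetlin relations
$$\delta_{il}\mid\delta_{i-1,l}\mid\delta_{i,l+1}.$$
These relations define a poset with least element $\delta_{g1}$ and greatest element $\delta_{gg}$. As in Step 3 of §4, blowing up all the ideals $(\delta_{ij},\delta_{i'j'})$ gives one chart of the form (4) for each linear extension. ∎

## 6. Shimura varieties and the boundary

Let $\mathscr S$ be a scheme or Deligne–Mumford stack of finite type over $O_E$ with a *local model diagram*, that is, a smooth morphism $\mathscr S\to[M/\mathcal G]$. Our modifications are equivariant and carry stable relatively ample divisors. They therefore pull back to projective modifications $\mathscr S^{\rm reg}$ and $\mathscr S^{\rm ss}$ of $\mathscr S$, with the same local structure for the smooth topology.

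At Iwahori level, the divisor $D$ of Lemma 4.1 defines a Weil divisor $D_{\mathscr S}$ on $\mathscr S$. The formation of $R(-,-)$ commutes with smooth base change, so
$$\mathscr S^{\rm ss}=\operatorname{Proj}R(\mathscr S,D_{\mathscr S}).$$
Consider an open immersion $\mathscr S\subset\overline{\mathscr S}$ with the following property.

**(T)** Étale locally, the pair $(\overline{\mathscr S},\mathscr S)$ is isomorphic to $(Z\times\mathbb A^r,\ Z\times\mathbb G_m^r)$ for some $O_E$-scheme $Z$ of finite type.

**Proposition 6.1.** *Assume Iwahori level and property (T). Let $\overline D$ be the closure of $D_{\mathscr S}$ in $\overline{\mathscr S}$. Then $R(\overline{\mathscr S},\overline D)$ is finitely generated. Its Proj is a small projective modification of $\overline{\mathscr S}$ that extends $\mathscr S^{\rm ss}$ and does not change the generic fibre. Together with the preimage of the boundary, it is a semistable pair.*

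*Proof.* Let $x$ be a geometric point of $\overline{\mathscr S}$. Choose an étale neighbourhood $V$ of $x$ with an étale map $V\to Z\times\mathbb A^r$ as in (T). Let $\rho:V\to Z$ be the projection, which is smooth. We always shrink $Z$ so that $\rho$ is surjective.

The preimage $V^\circ\subset V$ of $\mathscr S$ is dense in each fibre of $\rho$. So $V^\circ\to Z$ is smooth and surjective. Hence $Z$ and $V$ are normal and flat, with smooth generic fibres. This proves the assertions on the generic fibre.

Let $x$ lie in the special fibre. Replace $Z$ by an étale neighbourhood in which the components of the special fibre through $\rho(x)$ are geometrically unibranch at $\rho(x)$. The preimage of each such component is reduced and unibranch at $x$. Shrink $V$ so that every component of its special fibre contains $x$. Then these components are exactly the preimages of the components of the special fibre of $Z$. Therefore
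$$\overline D|_V=\rho^*D_Z$$
for a Weil divisor $D_Z$ on $Z$.

The pullback of $R(Z,D_Z)$ to $V^\circ$ is $R(V^\circ,D_{\mathscr S})$. This algebra is finitely generated, and its Proj is semistable and small over $V^\circ$. All three properties descend along the smooth surjection $V^\circ\to Z$. So $\widetilde Z=\operatorname{Proj}R(Z,D_Z)$ is a small projective semistable modification of $Z$.

Finally, $\operatorname{Proj}R(V,\overline D)=V\times_Z\widetilde Z$ is étale over $\widetilde Z\times\mathbb A^r$. Its boundary is the preimage of the coordinate hyperplanes. ∎

*Proof of Theorem A.* The stack $\mathcal A_{g,0}$ has a local model diagram [dJ]. Stroh's compactification is étale locally a torus embedding bundle, and for a smooth cone decomposition it satisfies (T) [St, §3.2]. Apply Proposition 5.1, Lemma 4.1 and Proposition 6.1. ∎

*Proof of Theorem C.* Kisin, Pappas and Zhou [KPZ, §1.1] construct an integral model with a local model diagram for the parahoric model of the adjoint group. Pulling back Theorem B gives the assertions about the open variety.

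These models are canonical in the sense of Pappas–Rapoport [DY, DvHKZ]. In the Hodge type case they are therefore the models obtained by normalization from a Siegel embedding. For smooth projective cone decompositions, those models have projective toroidal compactifications satisfying (T) ([Ma, Theorem 4.1.5], [LS, §2]). Apply Proposition 6.1. ∎

*Proof of Corollary D.* At Iwahori level the variety is the generic fibre of the interior of a projective semistable pair. For Siegel data at $p=2$, this follows from §5 and Proposition 6.1, applied to the compactifications just cited. The semistable comparison theorem [Ts, Ya] gives the assertion at this level. Every parahoric contains an Iwahori subgroup. By the trace map, the cohomology at parahoric level is a direct summand of the cohomology at Iwahori level. ∎

## References

- [AW] D. Abramovich, J. Wang, *Equivariant resolution of singularities in characteristic 0*, Math. Res. Lett. 4 (1997).
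- [BK] A. Berenstein, D. Kazhdan, *Geometric and unipotent crystals II*, Contemp. Math. 433 (2007).
- [BZ] A. Berenstein, A. Zelevinsky, *Tensor product multiplicities, canonical bases and totally positive varieties*, Invent. Math. 143 (2001).
- [DvHKZ] P. Daniels, P. van Hoften, D. Kim, M. Zhang, *On a conjecture of Pappas and Rapoport*, arXiv:2403.19771.
- [DY] P. Daniels, A. Youcis, *Canonical integral models of Shimura varieties of abelian type*, Forum Math. Sigma (2025).
- [dJ] A. J. de Jong, *The moduli spaces of principally polarized abelian varieties with $\Gamma_0(p)$-level structure*, J. Algebraic Geom. 2 (1993).
- [F1] G. Faltings, *Explicit resolution of local singularities of moduli-spaces*, J. reine angew. Math. 483 (1997).
- [F2] G. Faltings, *Toroidal resolutions for some matrix singularities*, Progr. Math. 195 (2001).
- [Ge1] A. Genestier, *Un modèle semi-stable de la variété de Siegel de genre 3 avec structures de niveau de type $\Gamma_0(p)$*, Compositio Math. 123 (2000).
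- [Ge2] A. Genestier, *A toroidal resolution for the bad reduction of some Shimura varieties*, arXiv:math/9912054.
- [GS] A. Goncharov, L. Shen, *Geometry of canonical bases and mirror symmetry*, Invent. Math. 202 (2015).
- [Go] F. Gora, *Local models, Mustafin varieties and semi-stable resolutions*, arXiv:1912.12492.
- [Gö1] U. Görtz, *On the flatness of local models for the symplectic group*, Adv. Math. 176 (2003).
- [Gö2] U. Görtz, *Computing the alternating trace of Frobenius on the sheaves of nearby cycles on local models for $\mathrm{GL}_4$ and $\mathrm{GL}_5$*, J. Algebra 278 (2004).
- [HPR] X. He, G. Pappas, M. Rapoport, *Good and semi-stable reductions of Shimura varieties*, J. Éc. polytech. Math. 7 (2020).
- [KKMS] G. Kempf, F. Knudsen, D. Mumford, B. Saint-Donat, *Toroidal embeddings I*, Lecture Notes in Math. 339 (1973).
- [KPZ] M. Kisin, G. Pappas, R. Zhou, *Integral models of Shimura varieties with parahoric level structure, II*, arXiv:2409.03689.
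- [La] L. Lafforgue, *Pavages des simplexes, schémas de graphes recollés et compactification des $\mathrm{PGL}_r^{n+1}/\mathrm{PGL}_r$*, Invent. Math. 136 (1999); erratum, 145 (2001).
- [LS] K.-W. Lan, B. Stroh, *Nearby cycles of automorphic étale sheaves*, Compositio Math. 154 (2018).
- [Li] P. Littelmann, *Cones, crystals, and patterns*, Transform. Groups 3 (1998).
- [Lu] G. Lusztig, *Total positivity in reductive groups*, Progr. Math. 123 (1994).
- [Ma] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, Ann. Sci. Éc. Norm. Supér. 52 (2019).
- [Pa] G. Pappas, *On the arithmetic moduli schemes of PEL Shimura varieties*, J. Algebraic Geom. 9 (2000).
- [PaZa] G. Pappas, I. Zachos, *Regular integral models for Shimura varieties of orthogonal type*, Compositio Math. 158 (2022).
- [PZ] G. Pappas, X. Zhu, *Local models of Shimura varieties and a conjecture of Kottwitz*, Invent. Math. 194 (2013).
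- [Pr] R. Proctor, *Bruhat lattices, plane partition generating functions, and minuscule representations*, European J. Combin. 5 (1984).
- [Sta] R. Stanley, *Two poset polytopes*, Discrete Comput. Geom. 1 (1986).
- [St] B. Stroh, *Compactification de variétés de Siegel aux places de mauvaise réduction*, arXiv:0810.0117.
- [Ts] T. Tsuji, *$p$-adic étale cohomology and crystalline cohomology in the semi-stable reduction case*, Invent. Math. 137 (1999).
- [Ya] G. Yamashita, *$p$-adic Hodge theory for open varieties*, C. R. Math. 349 (2011).
- [YZZ1] J. Yang, I. Zachos, Z. Zhao, *On semi-stable integral models for Shimura varieties*, arXiv:2608.07105.
- [YZZ2] J. Yang, I. Zachos, Z. Zhao, *Regular integral models of Shimura varieties and a conjecture of Pappas*, arXiv:2610.09475.
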